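# Uniqueness of tangent cones for two-dimensional stationary and almost stationary integral varifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-dimensional stationary integral varifold has a unique tangent cone at every point, in every codimension and with no restriction on multiplicity. The same holds at infinity under quadratic area growth. The proof allows an error in the first variation, and so covers almost minimizing currents, currents mod $p$ and Almgren almost minimal sets under a sharp Dini condition. This removes the minimizing hypothesis from the theorems of White and of De Lellis, Spadaro and Spolaor.

## 1. Introduction

### Previous results

White [Wh] proved uniqueness of tangent cones for two-dimensional area minimizing integral currents. De Lellis, Spadaro and Spolaor [DSS] extended this to currents satisfying
$$\|T\|(B_r(a))\le \|T+\partial S\|(B_r(a))+\omega(r)r^2\qquad(\operatorname{spt}S\subset B_r(a))\tag{1.1}$$
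with $\omega(r)=Cr^\alpha$. There are versions at the boundary [HM, DNS] and at infinity [Ri]. For two-dimensional almost minimal sets, uniqueness is due to Taylor [Ta] in $\mathbb R^3$, and to David [Da] in $\mathbb R^n$ when a tangent cone has the "full length" property. All these proofs construct competitors.

For stationary integral varifolds, uniqueness was known in dimension one [AA1], and when a tangent cone has multiplicity one and a smooth link [AA2, Si]. See [ESV] for almost minimizers with such cones. A recent preprint [O] shows that the singular set has codimension at least one, which does not give uniqueness at singular points. Without integrality, uniqueness fails in dimension two [Ko].

Meeks conjectured that a proper minimal surface in $\mathbb R^3$ with quadratic area growth has a unique tangent cone at infinity; see [MW, Ga]. The case of density two follows from the recent classification of Bi [Bi].

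### New results

Let $V$ be an integral $2$-varifold in an open set $U\subset\mathbb R^n$, with weight $\mu$, support $M$ and first variation $\delta V$. Write $\nabla^V$ for the tangential gradient and $Y^\perp$ for the component of $Y$ normal to $V$. A *gauge* is a nondecreasing function $\omega\ge0$.

**Definition.** $V$ is *$\omega$-stationary* if
$$|\delta V(\phi Y)|\le \sqrt{\omega(r)}\,r\,\big\|[\phi]\,Y^\perp\big\|_{L^2(\mu)}+\omega(r)r^2\big\|[\phi]\big\|_{L^\infty(\mu)},\qquad [\phi]:=|\nabla^V\phi|+\frac{|\phi|}r,\tag{1.2}$$
whenever $B_{2r}(a)\subset U$, $\phi\in C^1_c(B_r(a))$, and $Y$ is either a constant unit vector or $(x-a)/r$.

Stationary varifolds are the case $\omega=0$. Our hypothesis on the gauge is
$$\int_0\sqrt{\omega(r)}\,\frac{dr}r<\infty.\tag{1.3}$$

**Theorem A.** (a) *If $V$ is $\omega$-stationary and (1.3) holds, then for every $a\in U$ the rescalings $(V-a)/r$ converge to a stationary integral cone as $r\downarrow0$.*

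(b) *If $V$ is stationary in $\mathbb R^n$ and $\mu(B_r)\le Cr^2$, then $V/r$ converges to a cone as $r\to\infty$.*

Part (b) proves Meeks's conjecture.

**Corollary B.** *The following two-dimensional objects have a unique tangent cone at every interior point, in any codimension.*

1. *Integral varifolds with mean curvature in $L^p$, $p>2$, including stationary integral varifolds in smooth Riemannian manifolds.*
2. *Integral currents, or currents mod $p$, satisfying (1.1) and (1.3).*
3. *Rectifiable sets that are almost minimal under Lipschitz deformations, with error $\omega(r)r^2$ satisfying (1.3).*

*Condition (1.3) is sharp. If it fails, $\omega(0+)=0$, and $\omega(r)/r^2$ is nonincreasing, then some integral current in $\mathbb R^3$ satisfies (1.1) near $0$ and has a continuum of tangent cones there.*

The gauge in (1.1) is understood to be locally independent of the centre, as in all the applications in [DSS]. We do not claim the power rate of [DSS] in our larger class, and we do not treat boundary points.

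The main step is a Łojasiewicz inequality. Put
$$\mathbb S=\partial B_1,\quad \hat x=x/|x|,\quad t=\log|x|,\quad \alpha=|x^\perp|/|x|,\quad \nu=|x|^{-2}\mu .$$
Fix $0\le\psi\in C_c^\infty(-1,1)$ with $\int\psi=1$, and let $E(V)=\int\psi(t)(1-\alpha^2)\,d\nu$. For a cone this is the length of the link.

**Theorem C.** *Let $V_k$ be $\omega_k$-stationary in $B_{1000}$, with bounded masses and $\int_0^{1000}\sqrt{\omega_k}\,dr/r\to0$. Suppose that $E(V_k)\to E_*$, that $0<\varepsilon_k\to0$, and that*
$$\omega_k(100)+\int_{|t|<3}\alpha^2\,d\nu_k\le\varepsilon_k .$$
*Then there is $\theta>1/2$ such that $|E(V_k)-E_*|\le\varepsilon_k^{\theta}$ for infinitely many $k$.*

Applied to cones with $\varepsilon_k=|E(V_k)-E_*|^2$, this also shows that *the lengths of stationary integral $1$-varifolds in a round sphere form a closed discrete set.*

Sections 4–7 show that, away from finitely many points of a well chosen sphere, $V_k$ separates into very flat pieces. Section 8 assembles them into a geodesic net with boundedly many edges. Section 9 proves a Łojasiewicz inequality for such nets that allows edges to collapse.

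Deducing uniqueness from a Łojasiewicz inequality is Simon's idea [Si]. Lemma 2.1 is a form of Allard's strong constancy lemma [A2]; a similar estimate is used in [O]. The use of identity (5.1) is modelled on moment of inertia arguments for colliding particles [Il].

## 2. Basic estimates

Here $V$ is $\omega$-stationary in $B_{1000}$, has mass at most $\Lambda$, and $\int_0^{1000}\sqrt\omega\,dr/r\le1$. We work in $B_{100}$. Constants depend on $n$ and $\Lambda$.

A *piece* in an open set $O$ is a relatively open and closed subset $W$ of $M\cap O$, carrying the restriction of $V$. It satisfies (1.2) whenever $W\cap\operatorname{spt}\phi$ is a compact subset of $B_r(a)$. To see this, multiply $\phi$ by a cutoff equal to $1$ near that set and to $0$ near $M\setminus W$.

Fix a smooth nonincreasing $\varphi\ge0$, constant near $0$ and compactly supported in $[0,1)$, with $\int_{\mathbb R^2}\varphi(|z|)\,dz=1$. For $0\le f\le1$ put
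$$I_f(a,r)=r^{-2}\int_W f\,\varphi(|x-a|/r)\,d\mu,\qquad I=I_1 .$$
The usual monotonicity computation gives
$$r\partial_rI_f\ge-\frac Cr\int_{W\cap B_r(a)}|\nabla^Vf|\,d\mu-r^{-2}\big|\delta W\big(f\varphi(|x-a|/r)(x-a)\big)\big|.\tag{2.1}$$
Take $f=1$ and use (1.2) and $\varphi'^2\le C\varphi$. It follows that
$$r\mapsto(1+I(a,r))\exp\Big(C\int_0^r\sqrt{\omega(u)}\,\frac{du}u\Big)\quad\text{is nondecreasing.}\tag{2.2}$$
Thus $\mu(B_r(a))\le Cr^2$. Also $I(a,r)\ge1-C\int_0^r\sqrt\omega\,du/u$ for almost every $a\in W$ by integrality, and hence for every $a\in W$ by continuity. Applying (1.2) componentwise gives
$$|\delta V(X)|\le C\sqrt{\omega(r)}\,r^2\|DX\|_\infty\qquad(X\in C^1_c(B_r(a))).\tag{2.3}$$

**Lemma 2.1.** *Let $(z,\xi)$ be orthogonal coordinates along and normal to an affine plane. Let $W$ be a piece in the cylinder over a disc $D_r$, with $|\xi|\le d\le r$. For each $\lambda<1$ there is an integer $Q\ge0$ such that*
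$$\int_{W\cap\{z\in D_{\lambda r}\}}|\nabla^V\xi|^2d\mu+\big|z_\#(\mu|_W)-Q\mathcal L^2\big|(D_{\lambda r})\le C_\lambda\big(d^2+\omega(2r)r^2\big).$$

*Proof.* Scale to $r=1$ and put $e=d^2+\omega(2)$. We may assume $e$ is small. We shrink the disc slightly finitely many times. Testing (1.2) with the components of $\phi(z)^2\xi$ and absorbing gives the first bound.

Let $m(z)$ be the integer-valued multiplicity of the projection of $W$. The Jacobian of the projection is $1+O(|\nabla^V\xi|^2)$. Testing with $\phi(z)e_i$ for horizontal $e_i$ therefore gives $|\int m\,\partial_i\phi|\le Ce\|\nabla\phi\|_\infty$. By Hahn–Banach, $\partial_im=\sum_j\partial_jX_{ij}$ for measures $X_{ij}$ of mass at most $Ce$.

Let $G=\sum\partial_i\partial_j\Delta^{-1}X_{ij}$. Then $H=m-G$ is harmonic. Testing $\nabla H$ against a radial mollifier gives $|\nabla H|\le Ce$. The Calderón–Zygmund weak $(1,1)$ estimate, applied after mollification, gives $|\{|G|>u\}|\le Ce/u$.

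Hence $|G|\le Ce$ on a set of positive measure, so $|H-Q|\le Ce$ for a bounded integer $Q\ge0$. Consequently $|\{m\ne Q\}|\le Ce$, and $\int(Q-m)_+\le Ce$ because $m\ge0$. For a fixed smooth cutoff $\chi$ we also have $|\int\chi(m-Q)|\le Ce$. Together these bound $\|m-Q\|_{L^1}$. ∎

When $d/r$ and $\omega$ are small, $Q$ is unique, and we call it the *multiplicity* of $W$. It is additive and agrees on overlapping discs of comparable size. By the lower density bound, it is positive if $W$ has a point over $D_{r/2}$. It is at most a constant $Q_0$.

Suppose $\int_0^{1000}\sqrt{\omega_k}\,dr/r\to0$. Then every varifold limit of pieces is stationary by (2.3). By (2.2) it has density at least one and the supports converge locally. It is rectifiable by Allard's rectifiability theorem [A1]. It is integral by Lemma 2.1, applied near points where it has a tangent plane.

We also use the theorem of [AA1] that a stationary integral $1$-varifold is locally a finite sum of geodesic segments.

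## 3. Theorem C implies the other results

### Proof of Theorem A

Let $a=0$. We may assume $\omega(r)\ge r$. For $f=f(\hat x)$ and compactly supported $g=g(t)$,
$$\delta V\Big(fg\frac{x}{|x|^2}\Big)=\int\big(fg'(1-\alpha^2)+2fg\alpha^2-g\,x^\perp\!\cdot\nabla f\big)\,d\nu.\tag{3.1}$$
Put
$$g_j(t)=\int_{t+j}^{t+j+1}\psi,\qquad E_j=E(e^jV),\qquad D_j=\int g_j\alpha^2d\nu,\qquad \omega_j=\omega(100e^{-j}).$$
We have $\sum_j g_j=1$ and $g_j^2+g_j'^2\le Cg_j$. So (3.1) and the radial case of (1.2) give
$$|E_j-E_{j+1}-2D_j|\le C\sqrt{\omega_jD_j}+C\omega_j\le D_j+C\omega_j .$$
Since $E_j\ge0$ and $\sum\omega_j<\infty$, we get $\sum D_j<\infty$ and $E_j\to E_*$. Every tangent varifold is therefore a stationary integral cone.

Set
$$R_j=\sum_{i\ge j}(D_i+\omega_i),\qquad Z_j=\sum_{i\ge j}\omega_i,\qquad \varepsilon_j=R_{j-4}-R_{j+5}.$$
There is $\theta\in(1/2,1)$ with $|E_j-E_*|\le\varepsilon_j^\theta$ for all large $j$. Otherwise a sequence $j_k\to\infty$ violating this with exponent $1/2+1/k$ would contradict Theorem C. Thus
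$$R_j\le \varepsilon_j^\theta+CZ_j .$$
Some $j\in[2^m+4,2^{m+1}]$ has $\varepsilon_j\le C2^{-m}R_{2^m}$. Writing $v_m=(2^mR_{2^m})^{1/2}$, we obtain
$$v_{m+1}\le C2^{m(1/2-\theta)}(1+v_m)+C(2^mZ_{2^m})^{1/2}.$$
By monotonicity of $\omega$, (1.3) and Cauchy condensation,
$$\sum_m(2^mZ_{2^m})^{1/2}\le\sum_m\sum_{i\ge m}2^{(m+i)/2}\sqrt{\omega_{2^i}}\le C\sum_i2^i\sqrt{\omega_{2^i}}<\infty .$$
Hence $\sum v_m<\infty$. Cauchy–Schwarz on dyadic blocks gives $\sum\sqrt{\varepsilon_j}<\infty$.

For $f\in C^1(\mathbb S)$, (3.1) and (2.3) show that $T\mapsto\int f(\hat x)\psi(t+T)\,d\nu$ oscillates by at most $C_f\sqrt{\varepsilon_j}$ on $[j,j+1]$. So it converges as $T\to\infty$. All tangent cones therefore have the same weight and, being rectifiable, coincide.

For (b), $E(e^{-j}V)$ increases to a finite limit, with increments $2D_{-j-1}$. The same argument applies with $j$ replaced by $-j$ and with $\omega_j=e^{-j}$. ∎

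### Proof of Corollary B

(1) The mean curvature $H$ of an integral varifold is normal almost everywhere [Br, Chapter 5]. Hence $|\delta V(\phi Y)|\le\|H\|_{L^2(B_r(a))}\|\phi Y^\perp\|_{L^2}$. By Hölder's inequality and the classical monotonicity formula, (1.2) holds locally with $\omega=Cr^{2-4/p}$. The Riemannian case follows by isometric embedding.

(2), (3) Deform by $x+s\phi Y$ if $Y$ is constant, and by $a+\sqrt{1+2s\phi/r}\,(x-a)$ if $Y$ is radial. In both cases the tangential Jacobian satisfies
$$J^2=\big(1+s\operatorname{div}_V(\phi Y)\big)^2+s^2|\nabla^V\phi|^2|Y^\perp|^2 .$$
For $|s|\,\|[\phi]\|_\infty\le1/4$ the deformation of $M$ stays in $B_{2r}(a)$. Almost minimality then gives
$$|\delta V(\phi Y)|\le 4\omega(2r)r^2/|s|+|s|\,\|[\phi]Y^\perp\|_2^2 .$$
Optimizing in $s$ proves (1.2) with gauge $16\omega(2r)$. So the tangent varifold is unique.

That varifold consists of finitely many planar sectors. Each tangent current is a cycle whose mass measure is dominated by its weight. By the constancy theorem there are only finitely many such cycles. The set of tangent currents is connected, so it is a single point.

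*Sharpness.* Fix a small $c>0$. By mollification choose $\beta(t)$ with $|\beta'|+|\beta''|\le c\sqrt{\omega(e^t)}$ and $\beta(t)\to-\infty$ as $t\to-\infty$. Rotate each circle $\{|x|=e^t,\ x_3=0\}$ about the $x_1$-axis by the angle $\beta(t)$. Near $0$ the resulting surface is a bi-Lipschitz disc, and every plane containing the axis is a tangent cone.

In $B_r(0)$ the surface has area at most $\pi r^2(1+c^2\omega(r))$, and its boundary is a great circle. Projection shows that every competitor has mass at least $\pi r^2$. Since $\omega(11r)\le121\omega(r)$, this proves (1.1) for $r\ge|a|/10$.

For $r<|a|/10$, the surface in $B_r(a)$ lies in a graph over a disc of radius $Cr$, with slope at most $Cc\sqrt{\omega(|a|)}\,r/|a|\le Cc\sqrt{\omega(r)}$. Projection again gives (1.1). ∎

## 4. Set-up for Theorem C

**Sequences.** Fix a nonprincipal ultrafilter on the indices $k$, and suppress $k$. Points, radii, pieces and nets are sequences. Limits are taken along the ultrafilter, and statements hold on a set of indices belonging to it. A *constant*, a *fixed* set, and the number implicit in "finitely many" do not depend on $k$.

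Write $a\lesssim b$ if $a\le Cb$ for a constant $C$, write $a\sim b$ if $a\lesssim b\lesssim a$, and write $a\ll b$ if $a/b\to0$. We use the following diagonal argument.

> **(U)** Let $\mathcal P_1\Rightarrow\mathcal P_2\Rightarrow\cdots$ be properties of a parameter, each defined index by index. If every sequence of parameters satisfies some $\mathcal P_m$, then a single $\mathcal P_m$ holds for all parameters.

Indeed, otherwise choose for each $k$ a parameter violating $\mathcal P_m$ with $m\le k$ as large as possible.

**A good sphere.** By the weak $(1,1)$ maximal inequality in $t$, after a dilation by $e^{-t_0}$ with $|t_0|\le1/2$ we have
$$\int_{|t|<\rho}|x^\perp|^2d\mu\le C\varepsilon\rho\qquad(0<\rho\le2).\tag{4.1}$$
We keep the notation $E$ for the value before this dilation. On all balls used below, $\omega\le\varepsilon$. Define
$$h=\sqrt\varepsilon\,|\log\varepsilon|,\qquad w(r)=hr^{1/4},\qquad \ell=h^{4/3}.$$
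Then $w(\ell)=\ell\gg\varepsilon$, and $w(r)\ll r$ exactly when $r\gg\ell$. From now on, planes pass through the origin.

**Blow-ups.** For $p\in\mathbb S$ and $\ell\le r\ll1$, the *blow-up* of a piece $W$ at $(p,r)$ is $\lim(W-p)/r$. It is stationary and integral. By (4.1), the vector $\lim p$ is tangent to it almost everywhere. It is therefore the product of a line with a stationary integral $1$-varifold. In particular its densities lie in $\frac12\mathbb N$, and it is a cone near each point.

**Tameness.** A ball $B_\rho(p)\subset O$ is *$C$-simple* for a piece $W$ in $O$ if $W\cap B_\rho(p)$ is a disjoint union of at most $C$ pieces, each within $Cw(\rho)$ of a plane.

We say $W$ is *$C$-tame on $G\subset\mathbb S$* if there is a nonempty $\Sigma\subset\mathbb S$ with at most $C$ points such that $B_\rho(p)$ is $C$-simple whenever
$$p\in G,\qquad \ell\le\rho\le\operatorname{dist}(p,\Sigma)/C .$$
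*Tame* means $C$-tame for some constant $C$. Tameness is preserved by finite unions of sets $G$ and by finite disjoint unions of pieces. It is automatic if $\operatorname{diam}G\lesssim\ell$, since we can put a point of $G$ in $\Sigma$.

For $\Theta\in\frac12\mathbb N$ we shall prove:

> **T($\Theta$).** Let $\ell\ll r\ll1$, and let $W$ be a piece in $B_r(p)$ whose blow-up at $(p,r)$ has density at most $\Theta$ at $0$. Then $W$ is tame on $\mathbb S\cap B_{cr}(p)$ for some constant $c>0$.

By a finite covering, T($\Theta$) gives tameness on any set whose rescaled limit is a compact set of interior points of density at most $\Theta$.

## 5. Nearly flat pieces

**Lemma 5.1.** *Let $r\ll1$ and $|t(a)|\ll1$. Let $W$ be a piece in $B_r(a)$ lying within $d$ of a plane, where $w(r)\le d\le r/20$, and let $\xi$ be the normal coordinate. For $\ell\le\rho\le r/20$, the set $\xi(W\cap B_\rho(a))$ is covered by $C$ balls of radius*
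$$C\big((\rho/r)^{1/3}d+w(\tau)\big),\qquad\tau=\rho+|t(a)|.$$
*Here $C$ depends only on $n$ and $\Lambda$.*

*Proof.* Fix $\bar x=(\bar z,\bar\xi)\in W\cap B_\rho(a)$. Complete $e_0=\bar z/|\bar z|$ to an orthonormal basis $e_0,e_1$ of the plane. Let $D(u)$ be the integral of $|\nabla^V\xi|^2=|e_0^\perp|^2+|e_1^\perp|^2$ over $W\cap\{|z-\bar z|<u\}$. Lemma 2.1 gives $D(r/4)\le Cd^2$.

This portion of $W$ has mass at most $Cu(u+d)$. On it $|t|\le C(\tau+u+d^2)$ and
$$|e_0^\perp|\le C\big(|x^\perp|+u|\nabla^V\xi|+d\big).$$

For a small constant $\vartheta$, choose $\beta\in C_c^\infty(-\frac12,\frac12)$ with $\beta'=1$ on $[-\vartheta,\vartheta]$ and $-C\vartheta\le\beta'\le1$. With $\zeta=(z-\bar z)/u$, use the field
$$X=u\big(\beta'(\zeta_0)\beta(\zeta_1)e_1-\beta(\zeta_0)\beta'(\zeta_1)e_0\big).$$
It is divergence free in the plane, so
$$\operatorname{div}_VX=-\beta'(\zeta_0)\beta'(\zeta_1)\big(|e_1^\perp|^2-|e_0^\perp|^2\big)+O_\vartheta\big(|e_0^\perp||e_1^\perp|\big).$$
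Apply (1.2) on a ball of radius comparable to $u+d$. Young's inequality, (4.1) and $\varepsilon r\le d^2$ give
$$D(\vartheta u)\le C\vartheta D(u)+C_\vartheta\big(d^2u/r+\varepsilon\tau\big)\qquad(\varepsilon\le u\le r/4).$$
Fix $\vartheta$ with $C\vartheta\le\vartheta^{2/3}$. Iteration gives $D(u)\le C\big((u/r)^{2/3}d^2+\varepsilon\tau\big)$.

Let $\sigma=C_1((\rho/r)^{1/3}d+w(\tau))\ge\ell$. We may assume $\sigma<\rho$. Let $f(\xi)$ be a standard cutoff between $B_{\sigma/2}(\bar\xi)$ and $B_\sigma(\bar\xi)$. By (2.1) and (1.2),
$$u\,\partial_uI_f(\bar x,u)\ge-C\big(\sqrt{D(u)}/\sigma+\sqrt\varepsilon+\varepsilon u/\sigma\big).$$
Integrate from $\sigma/2$ to $\rho$, using $\sqrt{\varepsilon\tau}\,|\log\varepsilon|\le w(\tau)$. For large $C_1$ we get $I_f(\bar x,\rho)\ge1-C/C_1-o(1)\ge1/2$.

Thus $W\cap B_{2\rho}(a)\cap\{|\xi-\bar\xi|<\sigma\}$ has mass at least $c\rho^2$. The upper mass bound allows only $C$ values $\bar\xi$ that are $2\sigma$-separated. ∎

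**Corollary 5.2.** *Let $p\in\mathbb S$ and $r\ll1$. If a piece in $B_r(p)$ lies within $Kw(r)$ of a plane, then $B_\rho(p)$ is $C_K$-simple for $\ell\le\rho\le r/20$.*

*Proof.* This is trivial if $Kw(r)>r/20$. Otherwise the components of the covering in Lemma 5.1 give pieces within $C_Kw(\rho)$ of affine planes $\{\xi=\xi_j\}$, with $|\xi_j|\le C_Kh$. In $B_\rho(p)$ each of these is within $C_Kh\rho\le C_Kw(\rho)$ of a linear plane. ∎

A *chart* at $q\in\mathbb S$ consists of orthonormal coordinates $(x_0,x_1,x')$ with $q=(1,0,0)$, together with $s=x_1/x_0$, $y=x'/x_0$ and $t$. The sets $\{y=a+bs\}$ lie in planes. A piece *over* $D\subset\mathbb R^2$ is a piece in $\{x_0>0,\ |y|<1,\ (s,t)\in D\}$. Write $W|K$ for its part over $K$.

**Lemma 5.3.** *Let $D$ be a fixed bounded open convex set, and let*
$$|z_*|+\sigma\lesssim r\ll1,\qquad w(r)\ll d\ll\sigma .$$
*Let $W$ be a piece of multiplicity $Q$ over $z_*+\sigma D$, with $|y-a-bs|\lesssim d$ and $|a|+|b|\ll1$. In the coordinates $\big(((s,t)-z_*)/\sigma,\ (y-a-bs)/d\big)$, it converges locally in the Hausdorff sense to the union of the graphs of Lipschitz functions $u_1(s),\dots,u_Q(s)$. With $u=(u_1,\dots,u_Q)$,*
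$$\sum u_i\ \text{is affine},\qquad \tfrac12(|u|^2)''=|u'|^2=\text{constant}.\tag{5.1}$$

*Proof.* Use orthogonal coordinates $(z,\xi)$ adapted to the plane $y=a+bs$ and centred at its point over $z_*$. Let $e_0$ be the radial direction there, and $e_1$ the other direction in the plane. The change of coordinates preserves the plane and has differential $\mathrm{Id}+o(1)$, so it does not affect the limit. Locally, Lemma 2.1 and (4.1) give
$$\int_W|\nabla^V\xi|^2d\mu\lesssim d^2,\qquad\int_W|e_0^\perp|^2d\mu\ll d^2 .\tag{5.2}$$

Over a disc of radius $\lambda\sigma$, with $\lambda$ a small constant, Lemma 5.1 splits $W$ into pieces of height $C\lambda^{1/3}d$. By Lemma 2.1 their multiplicities sum to $Q$, and those meeting the half disc have positive multiplicity. Hence the rescaled measures converge to $\int\sum_i\delta_{(z,u_i(z))}\,dz$ for a continuous unordered $Q$-tuple $u(z)$, and the supports converge locally.

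By Lemma 2.1, the following limits exist as locally finite measures in the variable $z/\sigma$:
$$\mathbf e=\lim d^{-2}z_\#\big(|\nabla^V\xi|^2\mu|_W\big),\qquad \mathbf f=\lim d^{-2}\Big(Q\mathcal L^2-z_\#\big((1-|e_1^\perp|^2)\mu|_W\big)\Big).$$
We use three kinds of test field, with $\phi=\phi(z/\sigma)$. In each case the error in (1.2) tends to zero, by (5.2) and $\sqrt\varepsilon\,\sigma\ll d$.

- The field $\sigma^{-1}f(z/\sigma,\xi/d)e_0$ shows that $u$ is independent of $t$. As it depends on one variable, we can label its values continuously.
- The field $\phi\nabla g-g\nabla\phi$ has tangential divergence $\phi\operatorname{div}_V\nabla g-g\operatorname{div}_V\nabla\phi$. Taking $g=\xi_j/d$ shows that $\sum u_i$ is affine. Taking $g=|\xi|^2/(2d^2)$ gives $\mathbf e=\frac12(|u|^2)''$.
- The field $\sigma d^{-2}\phi e_1$ gives $\partial_s\mathbf f=0$.

We prove by induction on $Q$ that $u$ is Lipschitz and
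$$\mathbf e=2\mathbf f=|u'|^2\,ds\,dt.\tag{5.3}$$
Let $Z$ be the set of $s$ where all the $u_i$ agree. Off $Z$, the piece splits locally into pieces of smaller multiplicity, so (5.3) holds by additivity.

In the interior of $Z$, all $u_i$ equal one affine function $\bar u$. There $W$ lies within $o(d)$ of an affine plane of slope $\kappa=|\bar u'|d/\sigma$. On that plane the area element is $1+\kappa^2/2+O(\kappa^4)$, and $|e_1^\perp|^2=\kappa^2+O(\kappa^4)$. Lemma 2.1, applied relative to it, gives $\mathbf e=Q|\bar u'|^2$ and $\mathbf f=\frac12Q|\bar u'|^2$. In particular this settles $Q=1$.

So (5.3) holds off $\partial Z$. Since $\partial_s\mathbf f=0$, the speed $|u'|$ has one constant value there. Subtract the affine mean from each $u_i$ to obtain $v$. Then $|v|^2$ is positive and convex on each component of the complement of $Z$. No such component can have both ends in $Z$, so $\partial Z$ has at most two points.

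Thus $u$ is Lipschitz. As $v=0$ on $\partial Z$, the measure $(|v|^2)''$ has no atom there, so $\mathbf e$ has no mass over $\partial Z$. Neither has $\mathbf f$, because $\partial_s\mathbf f=0$. This proves (5.3) and (5.1). ∎

For a function $F$, let $\operatorname{osc}(F,K)$ be the infimum of the radii $\rho$ such that $Q_0$ balls of radius $\rho$ cover $F(W|K)$. For pieces with $|y|\ll r$ we use two choices:
$$F=y-bs\quad(|b|\ll1),\qquad\text{or}\qquad F=r\,\frac{y-a}{s}\quad(|a|\ll r,\ \ s\sim r\text{ on the domain}).\tag{5.4}$$

Suppose $\operatorname{osc}(F,z_*+\sigma D)\lesssim d$, with scales as in Lemma 5.3. The components of the covering split $W$ into at most $Q_0$ pieces, on each of which $F=c+O(d)$. Level sets of $F$ lie in planes, so Lemma 5.3 applies to each piece.

The limit of $(F-c)/d$ is $U=u/\lambda$. Here $\lambda=1$ in the first case, and $\lambda$ is the positive affine function $\lim s/r$ in the second. Use the variable $\tau=\int ds/\lambda^2$. Then $U_\tau=\lambda u'-\lambda'u$, and (5.1) gives
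$$\tfrac12(|U|^2)_{\tau\tau}=|U_\tau|^2=\text{constant}.$$
Let $v^2$ be the sum of these constants over the pieces. For a compact convex $K\subset D$ with interior, let $|K|$ be the $\tau$-length of its projection. Then
$$v|K|\le C(Q_0)\lim d^{-1}\operatorname{osc}(F,z_*+\sigma K).\tag{5.5}$$
To see this, split again over the interior of $K$, using a covering that nearly realizes the oscillation on $K$. For each new piece, the identity above bounds the speed by $C\sup|U|/|K|$.

If $\sigma=r$, there are at most $Q_0$ curves in all, so conversely
$$\lim d^{-1}\operatorname{osc}(F,z_*+\sigma K)\le v|K|.\tag{5.6}$$

**Lemma 5.4.** *Let $\ell\ll r\ll1$, let $W$ be a piece over $rD$ with $|y|\ll r$, and let $F$ be as in (5.4). For fixed compact convex sets $K,K'\subset D$ with interior,*
$$\operatorname{osc}(F,rK')\lesssim\operatorname{osc}(F,rK)+w(r).$$
*The same holds with the diameter of the image in place of $\operatorname{osc}$.*

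*Proof.* We may assume $K\subset\operatorname{int}K'$. Put $K^\lambda=(1-\lambda)K+\lambda K'$ and $g(\lambda)=\operatorname{osc}(F,rK^\lambda)$, so that $g(1)\ll r$. It suffices to show $g(1/2)\lesssim g(0)+w(r)$, since we can enlarge $K'$ slightly and iterate finitely many times.

Suppose this fails, and choose $g_0$ with $g(0)+w(r)\ll g_0\ll g(1/2)$. For a large constant $\Gamma$, let
$$\lambda_j=\sup\{\lambda\le1:g(\lambda)\le\Gamma^jg_0\},\qquad \sigma_j=\lambda_{j+1}-\lambda_j.$$
Let $J$ be least with $\Gamma^Jg_0\ge g(1)$. Then $\sum_{j=1}^{J-1}\sigma_j\ge\frac12$ and $\sum_{j\ge0}\sigma_j\le1$. Hence some $1\le j<J$ satisfies
$$\sigma_j\ge\tfrac14\sigma_{j-1}+\tfrac18\Gamma^{j-J}.$$
Set $d=\Gamma^jg_0$ and $\sigma=r\sigma_j$. Then $w(r)\ll d\ll\sigma$. With $\lambda_-=\max(0,\lambda_j-5\sigma_j)$ we have
$$g(\lambda_-)\le d/\Gamma,\qquad g(\lambda_j+\sigma_j/2)>d,\qquad g(\lambda_j+3\sigma_j/4)\le\Gamma d .$$

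Take any $x\in W|rK^{\lambda_j+\sigma_j/2}$. There is a convex subset of $rK^{\lambda_j+3\sigma_j/4}$, of diameter at most $C\sigma$, containing two discs of radius $c\sigma$: one centred under $x$, and one inside $rK^{\lambda_-}$. Here $c,C$ do not depend on $\Gamma$.

Take the limit on this convex set. By (5.5) on the second disc, $v\le C/\Gamma$. Following the limit curve through $x$ shows that $F(x)$ is within $Cd/\Gamma$ of $F(W|rK^{\lambda_-})$. Hence $g(\lambda_j+\sigma_j/2)\le Cd/\Gamma$, a contradiction for large $\Gamma$.

For diameters, use the first assertion to split $W$ over a neighbourhood of $rK'$. A piece that misses $W|rK$ has multiplicity zero, so it also misses $W|rK'$. ∎

## 6. Necks

Let $\eta>0$ be a small constant, fixed in Lemma 6.1. A *neck* of width $\kappa\in\{1,\frac12,\dots,2^{-Q_0}\}$ is a piece over $\{r_-<s<r_+,\ |t|<\kappa s\}$ such that
$$|y|\le\eta s,\qquad w(r_-)\le\eta r_-,\qquad 2r_-\le r_+\ll1 .$$
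Its multiplicity is the same at all scales, by Lemma 2.1. For $2r_-\le r\le r_+/4$ put
$$K_r=\{r\le s\le2r,\ |t|\le\kappa s/2\},\qquad K'_r=\{\tfrac54r\le s\le\tfrac74r,\ |t|\le\kappa s/4\},$$
$$S(r)=\min_{a,b}\sup_{W|K_r'}|y-a-bs|,\qquad A_b(r)=\operatorname{osc}(y-bs,K_r),\qquad N_a(r)=\operatorname{osc}\Big(r\frac{y-a}s,K_r\Big).$$
In the $(s,y)$ coordinates these measure the distance from one line, from parallel lines, and from concurrent lines. Let $A(r)=\inf_{|b|\le\sqrt\eta}A_b(r)$.

**Lemma 6.1.** *For small $\eta$ there is a constant $C$ such that, if $r\le r'$, $|b|\le\sqrt\eta$ and $|a|\le\sqrt\eta\,r$, then*
$$A_b(r)\le C(r/r')^{3/4}A_b(r')+Cw(r),\tag{6.1}$$
$$N_a(r')\le C(r'/r)^{1/4}\big(N_a(r)+w(r)\big).\tag{6.2}$$
*If the multiplicity is positive and $(a,b)$ realizes $S(r)$, then $a,b$ satisfy these bounds and*
$$A_b(r)+N_a(r)\le C\big(S(r)+w(r)\big).\tag{6.3}$$

*Proof.* Fix a constant $\Gamma$, and first suppose $\eta\ll1$. We claim that for $r\le r'\le\Gamma r$,
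$$A_b(r)\le C_1\frac r{r'}A_b(r')+O(w(r)),\qquad N_a(r')\le C_1N_a(r)+O(w(r)),$$
where $C_1$ depends only on $Q_0$.

Let $d$ be the oscillation of the relevant function (5.4) over a slightly larger convex set containing $K_r\cup K_{r'}$. If $d\lesssim w(r)$ there is nothing to prove. Otherwise Lemma 5.4 shows that $d$ is comparable to the oscillation on each of $K_r$ and $K_{r'}$. The claim then follows from (5.5) and (5.6).

A minimizer for $S(r)$ has $|a|/r+|b|\le C\eta$, since the neck projects onto most of $K_r'$. Lemma 5.4 then gives (6.3).

By (U), these estimates hold with uniform constants once $\eta$ is a sufficiently small constant. Choose $\Gamma\ge C_1^8$ and iterate. The errors sum as stated because $w(r)=hr^{1/4}$. ∎

**Lemma 6.2.** *There is a constant $L$ with the following properties. Unions are over all $j\ge0$ for which the radii lie in $[2r_-,r_+/4]$.*

(a) *If $S(r)>L(A(r)+w(r))$, then over the interior of $\bigcup_jK_{2^{-j}r}$ the neck splits into two necks of smaller multiplicity.*

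(b) *If $|a|\le\sqrt\eta\,r$ and $S(r)>L(N_a(r)+w(r))$, the same holds over the interior of $\bigcup_jK_{2^jr}$.*

(c) *Each value of $y/s$ on $W|K'_{2^jr}$ is within $L(N_0(r)+w(r))/r$ of a value on $W|K_r$.*

*Proof.* By (6.1), the image of $y-bs$ over the first union is covered by closed balls with total radius at most $C(A_b(r)+w(r))$. By (6.2), the image of $(y-a)/s$ over the second is covered by closed balls with total radius at most $C(N_a(r)+w(r))/r$.

In each case, any union of components of the covering defines a neck of width $\kappa/2$. Under the hypothesis of (a) or (b), at least two components meet the image of $W|K'_r$. Both give necks of positive multiplicity, which proves (a) and (b). In (c), the component containing the given value defines a neck of positive multiplicity, and this neck must meet $W|K_r$. ∎

**Lemma 6.3.** *Let $Q\le Q_0$ and assume* T($Q$)*. A neck of multiplicity at most $Q$ and width at least $2^{Q-Q_0}$ is tame on $\mathbb S\cap\{2r_-\le s\le r_+/2,\ |y|\le s\}$.*

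*Proof.* We use induction on $Q$. A neck of multiplicity zero is empty near this set.

First consider a range $r\le s\le Cr$ with $C$ constant. If $r\lesssim\ell$, tameness is automatic. Otherwise Lemma 2.1 and monotonicity bound the densities of the blow-up by $Q+\frac14$, hence by $Q$, and T($Q$) applies. So we may disregard finitely many such ranges.

Use radii in $2^{\mathbb Z/4}$, so that consecutive sets $K'_r$ overlap. Let $r_1$ be the largest radius satisfying the hypothesis of Lemma 6.2(a), or the smallest radius if there is none. By induction the neck is tame for $s\le r_1$. Above $r_1$ we have $S\le L(A+w)$.

Let $r_2$ be the first radius above $r_1$ with $A(r_2)>L'w(r_2)$, where $L'$ is twice the constant in (6.1). Between $r_1$ and $r_2$ we have $S\lesssim w$, so Corollary 5.2 gives tameness. If $r_2$ does not exist, we are done.

Take $a$ from a minimizer for $S(r_2)$. By (6.3), $N_a(r_2)\le CA(r_2)$. For $r\ge r_2$, (6.1)–(6.3) give
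$$S(r)+w(r)\ge cA(r)\ge c'(r/r_2)^{3/4}A(r_2),\qquad N_a(r)+w(r)\le C(r/r_2)^{1/4}A(r_2).$$
So Lemma 6.2(b) applies at a constant multiple of $r_2$, unless the neck ends first. Induction gives tameness beyond that radius. ∎

**Lemma 6.4.** *Let $W$ be a piece in $B_r(q)$, and let $\ell\le\rho\ll r\ll1$. Suppose its blow-up at $(q,\rho')$ is a nonzero cone whenever $\rho\ll\rho'\ll r$. Take a tangent cone at infinity of its blow-up at $(q,\rho)$, and charts at $q$ whose positive $s$-axes converge to the rays of its cross-section.*

*For every sufficiently small constant $\eta'>0$ there is a constant $K$ such that*
$$W\cap\{K\rho<|\hat x-q|<r/K,\ |t|<|\hat x-q|/2\}$$
*is covered by necks of width $1$, one in each chart, with $|y|\le\eta's$.*

*Proof.* Take $\eta'\le\eta$ much smaller than the angles between the rays, and a constant $\zeta$ much smaller than $\eta'$. By (U) there is $K_1$ such that, for $K_1\rho\le\rho'\le r/K_1$, the set $W\cap B_{\rho'}(q)$ is within Hausdorff distance $\zeta\rho'$ of a cone with vertex $q$ that is invariant along $q$.

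Choose $R_0\sim\rho$ so large that $R_0\ge K_1\rho$, $w(R_0)\le\zeta R_0$, and $W\cap B_{1000R_0}(q)$ lies within $\zeta R_0$ of the chosen tangent cone. The function $R=(s^2+|y|^2)^{1/2}$ is the same in all the charts. Let $R_1\in[100R_0,r/(100K_1)]$ be maximal such that $W\cap\{R_0<R<R_1,\ |t|<R\}$ lies in the union of the sectors $|y|\le\eta's$.

Each sector defines a neck over $R_0<s<R_1/2$. Lemma 6.2(c), starting at $2R_0$, gives $|y|\le C\zeta s$ over $K'_{r'}$ for some $r'\in[R_1/16,R_1/8]$. So every ray of the cone approximating $W$ in $B_{10R_1}(q)$ is within $C\zeta$ of an axis. The sector inclusion therefore extends to $R<2R_1$. By maximality, $R_1=r/(100K_1)$. ∎

## 7. Finitely many exceptional points

**Proposition 7.1.** T($\Theta$) *holds for every $\Theta$, and $M$ is tame on $\mathbb S$.*

*Proof.* For $\Theta<1$ the piece is empty near $p$. Assume T($\Theta-\frac12$), and let the density be $\Theta$. After multiplying $r$ by a small constant, the blow-up is a cone. Then (2.2) gives
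$$I(q,\rho)\le\Theta+o(1)\qquad(q\in B_{r/4}(p),\ \rho\le r/2).$$
Suppose $q\in\mathbb S\cap B_{r/4}(p)$, $\ell\le\rho\ll r$ and $I(q,\rho)\ge\Theta-\frac14$. For $\rho\ll\rho'\ll r$, the blow-up at $(q,\rho')$ has density $\Theta$ at $0$ and mass ratios at most $\Theta$. It is therefore a cone, and Lemma 6.4 applies to $(q,\rho)$.

**Case 1: the cone is not a multiple of a plane.** By the balancing condition, each of its rays has multiplicity less than $\Theta$.

Choose $q\in\mathbb S\cap\overline B_{r/8}(p)$ and $\rho\in[\ell,r/2]$ with $I(q,\rho)\ge\Theta-\frac14$ and $\rho$ minimal. Then $\rho\ll r$ and $|q-p|\ll r$. Apply Lemma 6.4 with $\eta'$ so small that, at the outer scale, each neck contains at most one ray of the cone. The necks have multiplicity less than $\Theta$, so they are tame by Lemma 6.3.

It remains to treat $B_{K\rho}(q)$ for a constant $K$. If $\rho\sim\ell$ this is automatic. Otherwise minimality gives $I(\cdot,\rho/2)<\Theta-\frac14$ on $\mathbb S$ within distance $O(\rho)$ of $q$. All densities of the blow-up at $(q,\rho)$ are then less than $\Theta$, and induction applies.

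**Case 2: the cone is a plane of multiplicity $Q=\Theta$.** Put
$$f(q,\rho)=\inf_\pi\ \sup_{W\cap B_\rho(q)}\operatorname{dist}(\cdot,\pi),$$
the infimum being over planes. Call $(q,\rho)$ an *$m$-pinch* if $q\in\mathbb S\cap B_{r/8}(p)$, $\rho\le r/m$, and
$$I(q,\rho)\ge Q-\tfrac1m,\qquad mw(\rho)\le f(q,\rho)\le\tfrac\rho m,\qquad f(q,\lambda\rho)\le2\lambda f(q,\rho)\quad(\tfrac1m\le\lambda\le1).$$

*Claim.* There is a constant $m$ such that, for every $m$-pinch, $W$ is $m$-tame on $\mathbb S\cap\{m\rho\le|x-q|\le r/m\}$.

By (U), it suffices to consider a pair that is an $m$-pinch for every constant $m$. In the unit ball its blow-up is a plane of multiplicity $Q$ through $0$. By monotonicity this holds everywhere. Lemma 6.4 gives two necks of multiplicity $Q$.

Put $d=f(q,\rho)$. Lemmas 5.4 and 5.3 give a limit $u$ on $\mathbb R$. Adjust the reference plane $y=a+bs$ so that $\sum u_i=0$. Then $u\ne0$ by the definition of $d$, and $u(0)=0$ by the last pinch condition.

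By (5.1), $|u|^2=s^2|u'|^2$, and hence $|u-su'|=0$. So each $u_i$ is linear on each half-line, and on each half-line the slopes are not all equal. At a radius $r'\sim\rho$ in either neck we therefore have $S(r')\gtrsim d$, whereas $N_a(r')+w(r')\ll d$. By Lemma 6.2(b), both necks split outwards into necks of smaller multiplicity. These are tame by Lemma 6.3, which proves the claim.

We now prove tameness on $\mathbb S\cap B_{r/(4m)}(p)$. Let $\mathcal A$ be the set of $m$-pinches with $|q-p|+2m\rho\le r/(2m)$.

- If $\mathcal A$ is nonempty, choose $(q,\rho)\in\mathcal A$ with $\rho$ less than twice the infimum of the radii. Put $G=\mathbb S\cap\overline B_{m\rho}(q)$.
- If $\mathcal A$ is empty, put $\rho=r$ and $G=\mathbb S\cap\overline B_{r/(4m)}(p)$.

By the claim it suffices to treat $G$, and we may assume $\rho\gg\ell$. By compactness it suffices to prove tameness in some ball $B_{c\rho}(q')$ for each $q'\in G$.

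Induction and Case 1 do this unless the blow-up at $(q',\rho)$ is a plane of multiplicity $Q$ near $0$. In that event take $\rho'=c\rho$ with $c$ small, and put $d=f(q',\rho')\ll\rho'$. If $d\lesssim w(\rho')$, use Corollary 5.2.

Otherwise Lemmas 5.4 and 5.3 give a limit $u\ne0$ with $\sum u_i=0$. If $u(0)\neq0$, then $W$ splits near $q'$ into pieces of smaller multiplicity, and induction applies. If $u(0)=0$, then $u$ is homogeneous as above, so $f(q',\lambda\rho')=(\lambda+o(1))d$ for each constant $\lambda\in(0,1]$. For a small constant $\lambda$ this puts $(q',\lambda\rho')$ in $\mathcal A$, contradicting our choice. This proves T($\Theta$).

Finally, blow-ups of $M$ have bounded density. So $M$ is tame on $\mathbb S\cap B_r(p)$ for every $p\in\mathbb S$ and every $r\ll1$. By (U) the same holds for some constant $r$. Finitely many such balls cover $\mathbb S$. ∎

## 8. Approximation by a finite net

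Let $\Sigma$ be the finite set given by Proposition 7.1, and put $\varrho=\operatorname{dist}(\cdot,\Sigma)$. Discarding redundant points, we may assume that mutual distances in $\Sigma$ are $\gg\ell$.

A *net* $P$ is a finite sum of geodesic arcs in $\mathbb S$, each of length at most $1$, with repetitions allowed. Let $L(P)$ be its length. At a vertex $v$ put
$$\Omega_v=\sum_{e\ni v}v\wedge\tau_{e,v},$$
where $\tau_{e,v}$ is the unit tangent of the edge $e$ leaving $v$. The bivector $x\wedge\tau$ is constant along an oriented geodesic, so $\sum_v\Omega_v=0$.

Say that $P$ *fits at $p\in\mathbb S$* with constant $C$ if the following holds for some $r\in[\varrho(p)/C,\varrho(p)]$. In $B_r(p)$ there are decompositions $M=\bigsqcup W_j$ into pieces and $P=\sum P_j$, with at most $C$ terms, such that:

- $W_j$ lies within $Cw(r)$ of a plane $\pi_j$ that contains an edge of $P$ and passes within $r/100$ of $p$;
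- $P_j$ consists of as many graphs over $\pi_j\cap\mathbb S$ as the multiplicity of $W_j$, with height at most $Cw(r)$ and slope at most $Cw(r)/r$.

**Lemma 8.1.** *There are a net $P$ with a constant number of edges and a constant $C$ such that $P$ fits with constant $C$ wherever $\varrho\ge C\ell$. Every vertex with $\varrho(v)\gg\ell$ satisfies $|\Omega_v|\lesssim w(\varrho(v))/\varrho(v)$.*

*Proof.* **One scale.** Fix $q\in\Sigma$ and $\ell\ll R\lesssim1$. Rescale by $R$ about $q$, unless $R\sim1$, and let $\Sigma_\infty$ be the limit of $\Sigma$. Among great circles passing within $O(R)$ of $q$, call two *equivalent* if they are within $O(w(R))$ of each other on balls of radius $O(R)$ about $q$.

Near each limit point outside $\Sigma_\infty$ there is a simple ball of radius comparable to $R$. Assign to each equivalence class the total multiplicity of the pieces whose planes belong to it.

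This number does not depend on the decomposition. Indeed, two decompositions have a common refinement, and by Lemma 2.1 a piece of positive multiplicity can be $O(w(R))$-close to two planes only if they are equivalent. So the multiplicity of a class is locally constant along its limit geodesic, away from $\Sigma_\infty$.

On a compact set avoiding $\Sigma_\infty$, only finitely many classes occur. Arcs of one representative from each class, taken with these multiplicities, fit on that set. By (U) the fitting constant is uniform there. Any two fitting families agree class by class.

**Intermediate scales.** If a blow-up at $(q,R)$ is not a cone, its density at infinity exceeds its density at $0$ by at least $\frac12$. By (2.2) this happens for only finitely many mutually incomparable $R$. Choose
$$\ell=r_0\ll r_1\ll\dots\ll r_N=1$$
so that all these radii, for all $q\in\Sigma$, and all mutual distances in $\Sigma$ are comparable to members of the list.

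For $r_{i-1}\ll R\ll r_i$, the first step gives nearly radial arcs that fit on $\{R/8\le|x-q|\le8R\}$. The families for $R$ and $2R$ can be matched within $O(w(R))$. By (U), both statements hold with uniform constants for $Kr_{i-1}\le R\le r_i/K$, with $K$ a large constant.

Follow one arc through the matchings at the dyadic radii $R_j$ of this range. In the central projection at $q$ we obtain lines with directions $\tau_j$ and nearest points $a_j$ to the origin. They satisfy
$$|a_{j+1}-a_j|+R_j|\tau_{j+1}-\tau_j|\le Cw(R_j).$$
Take the line through the first $a_j$ with the last direction $\tau_j$. Since $w(R_j)$ increases geometrically and $w(R_j)/R_j$ decreases geometrically, this line is within $Cw(R_j)$ of the $j$th line at scale $R_j$, for every $j$. So a bounded number of arcs fits on the whole annulus, wherever $\varrho\gg\ell$.

**Gluing.** For each $i$, take one such annulus for each class of $\Sigma$ modulo distance $O(r_{i-1})$. For large $K$ these annuli are disjoint. Their complement consists of balls of radius $O(\ell)$ about $\Sigma$ and finitely many regions covered by the first step.

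At an interface of radius $R\gg\ell$, both families fit on a shell of thickness comparable to $R$. Match them class by class, and join matched arcs by geodesics across the shell. The joining arcs belong to the same classes, and the new angles are $O(w(R)/R)$. Leave the ends near $\Sigma$ free, and subdivide long arcs.

The resulting net fits wherever $\varrho\gg\ell$. Principle (U) gives the uniform statement. ∎

Let $V_P$ be the cone over $P$, with weight $\mu_P$. Let $B_r(p)$ be a ball in which $P$ fits. If $G(x,T)$ is supported over $B_{r/2}(p)$ and $|G|+r|\nabla_xG|+|\nabla_TG|\lesssim1$, then Lemma 2.1 gives
$$|V(G)-V_P(G)|\lesssim r\,w(r).\tag{8.1}$$
If $G=G(x)$ is bounded and supported in a ball of radius $r'\ge w(r)$ inside $B_{r/2}(p)$, the same lemma gives
$$\Big|\int G\,d(\mu-\mu_P)\Big|\lesssim w(r)^2+r'^2\max_j\sup_{\operatorname{dist}(x,\pi_j)\le Cw(r)}|G(x)-G(\pi_jx)|,\tag{8.2}$$
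where $\pi_jx$ is the orthogonal projection.

For a nonempty proper set $\mathcal C$ of vertices, let $R_{\mathcal C}$ be its distance from the other vertices. Put
$$b(P)=\max_{\mathcal C}R_{\mathcal C}^{3/4}\Big|\sum_{v\in\mathcal C}\Omega_v\Big| .$$

**Lemma 8.2.** *We have $b(P)\lesssim h$.*

*Proof.* Write $R=R_{\mathcal C}$. We must bound the sum by $Cw(R)/R$, which is trivial if $R\lesssim\ell$. Otherwise $\mathcal C$ is a union of classes of vertices modulo distance $o(R)$, and we treat one class. If $\varrho\gtrsim R$ on it, Lemma 8.1 applies to each vertex.

Otherwise the class lies within $o(R)$ of some $q\in\Sigma$. Take $r=cR$ so small that $B_{4r}(q)$ contains no vertex or point of $\Sigma$ except those within $o(R)$ of $q$. Let $\chi$ be a cutoff on $\mathbb S$ between $B_r(q)$ and $B_{2r}(q)$. For a unit skew-symmetric matrix $A$ and a small constant $c'$, put
$$X=\chi(\hat x)\,\psi\big(t/(c'r)\big)\,Ax .$$
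By (2.3), $|\delta V(X)|\lesssim\sqrt\varepsilon\,r$.

We have $\operatorname{div}_V(Ax)=0$ and $Ax\cdot\nabla^Vt=-Ax\cdot x^\perp/|x|^2$. So the term of $\delta V(X)$ containing $\psi'$ is $O(\sqrt{\varepsilon r})$, by (4.1). The term containing $\nabla\chi$ is supported where $\varrho\sim r$. By (8.1) it equals $\delta V_P(X)+O(w(r))$.

Thus $|\delta V_P(X)|\lesssim w(r)$. Integrating along the edges shows that $|\delta V_P(X)|\sim r\,|\langle A,\sum\Omega_v\rangle|$, with the sum over the class. Since $A$ is arbitrary, the lemma follows. ∎

**Lemma 8.3.** *We have $|E-L(P)|\lesssim h^{41/40}$.*

*Proof.* Put $r_*=h^{1/10}$, so that $w(r_*)=h^{41/40}$, and
$$m(f,r)=\int f(\hat x)\,r^{-1}\psi(t/r)\,d\nu .$$
For the cone $V_P$, the corresponding quantity is $\int_Pf$. Apply (3.1) with $f=1$ and $g'=\psi(t+t_0)-r_*^{-1}\psi(t/r_*)$. The radial case of (1.2) gives
$$|E-m(1,r_*)|\lesssim\varepsilon/r_* .$$

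**Near $\Sigma$.** Let $K$ be a large constant. Choose smooth cutoffs $f_r$ on $\mathbb S$ equal to $1$ on $\{\varrho\le Kr\}$, supported in $\{\varrho\le2Kr\}$, and with $|\nabla f_r|\lesssim1/r$. For $\ell\le r\le r_*$ we have
$$|m(f_r,r)-m(f_r,r/2)|\lesssim\sqrt{\varepsilon r},\qquad\Big|m(f_r-f_{r/2},r/2)-\int_P(f_r-f_{r/2})\Big|\lesssim w(r).$$
The first estimate follows from (3.1), (4.1) and (2.3) on boundedly many balls of radius $O(r)$. The second follows from (8.1).

Sum over dyadic radii down to $r\sim\ell$, where $m(f_r,r)$ and $\int_Pf_r$ are $O(\ell)$. This gives
$$\Big|m(f_{r_*},r_*)-\int_Pf_{r_*}\Big|\lesssim w(r_*).$$

**Away from $\Sigma$.** Here we need cutoffs that are nearly constant in the directions normal to the edges. Let $\sigma=h^{1/2}$, and let $\mathcal N\subset\mathbb S$ be the $\sigma$-neighbourhood of the great circles containing the edges of $P$.

For each $p\in\mathbb S$ we construct $\chi:\mathcal N\to[0,1]$, equal to $1$ in $B_{r_*/2}(p)$ and to $0$ outside $B_{r_*}(p)$, such that
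$$|\chi(\hat x)-\chi(\widehat{\pi x})|\lesssim\sigma h/r_*^2\tag{8.3}$$
whenever $\pi$ is the plane of an edge, $|x|\sim1$ and $\operatorname{dist}(x,\pi)\lesssim h$.

For two such planes $\pi,\pi'$, diagonalize the quadratic form $\operatorname{dist}(\cdot,\pi')^2$ on $\pi$. This gives a point $x_{\pi,\pi'}\in\pi\cap\mathbb S$ with
$$\operatorname{dist}(x,\pi')\ge c\,\|\pi-\pi'\|\operatorname{dist}(x,\{\pm x_{\pi,\pi'}\})\qquad(x\in\pi\cap\mathbb S).$$
Choose a shell about $p$ in $B_{r_*}(p)\setminus B_{r_*/2}(p)$, of thickness comparable to $r_*$. Choose it at distance $\gtrsim r_*$ from all the points $\pm x_{\pi,\pi'}$ and from the point of each circle nearest to $p$.

The circles that meet this shell cross it at angles bounded below. If two of them come within $10\sigma$ of each other there, their planes differ by $O(\sigma/r_*)$. So each component of $\mathcal N$ in the shell lies within $O(\sigma)$ of a single arc, and all its planes are within $O(\sigma/r_*)$ of that arc's plane.

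On each component, let $\chi$ pass from $1$ to $0$ as a function of the angular coordinate in that plane, with derivative $O(1/r_*)$. Its derivatives normal to any plane of the component are $O(\sigma/r_*^2)$. This proves (8.3).

Cover $\mathcal N$ by $O(1/r_*)$ balls $B_{r_*/2}(p_i)$ whose doubles have bounded overlap. The functions $\tilde\chi_i=\chi_i\prod_{j<i}(1-\chi_j)$ form a partition of unity on $\mathcal N$ and satisfy (8.3). By fitting, every point of $M$ contributing to $m(1-f_{r_*},r_*)$ lies within $O(h)$ of the plane of an edge.

Apply (8.2) to $G=\tilde\chi_i(1-f_{r_*})\psi(t/r_*)|x|^{-2}$ and divide by $r_*$. Projection onto $\pi_j$ changes $t$ by $O(h^2)$. So each ball contributes $O((h^2+\sigma h)/r_*)$. The boundedly many balls on which $f_{r_*}$ is nonconstant contribute an additional $O(w(r_*))$. Hence
$$\Big|m(1-f_{r_*},r_*)-\int_P(1-f_{r_*})\Big|\lesssim\frac{h^2+\sigma h}{r_*^2}+w(r_*)\lesssim h^{41/40}.$$
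Adding the three estimates proves the lemma. ∎

## 9. A Łojasiewicz inequality for collapsing nets

We use standard facts about globally subanalytic sets [vD, DM]. They are closed under first-order definitions and admit definable choice. Such subsets of $\mathbb R$ are finite unions of points and intervals. Such functions of one variable have convergent Puiseux expansions at $0+$.

**Lemma 9.1.** *Fix a finite graph and a number $L_0$. There are $\gamma,c,\tau_0>0$ such that every net $P$ with this graph, with distinct vertices and $|L(P)-L_0|<\tau_0$, satisfies*
$$b(P)\ge c\,|L(P)-L_0|^{1-\gamma}.$$

*Proof.* The functions $L$ and $b$ are globally subanalytic in the positions of the vertices. If $|L-L_0|$ takes no small positive values, there is nothing to prove.

Otherwise, for small $\tau>0$, let $\beta(\tau)$ be the infimum of $b$ on $\{|L-L_0|=\tau\}$. Choose a globally subanalytic curve $(x_v(\tau))_v$ in these sets with $b\le\beta(\tau)+\tau$. The Puiseux expansions of the $x_v$ and of their differences give, for some $a\in(0,1]$,
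$$|x_v'|\le C\tau^{a-1},\qquad|x_v'-x_{\tilde v}'|\le C\tau^{-1}|x_v-x_{\tilde v}| .$$
Therefore the bivectors $\Xi_v=x_v\wedge x_v'$ satisfy
$$|\Xi_v-\Xi_{\tilde v}|\le C\tau^{-1}\min\big(\tau^a,|x_v-x_{\tilde v}|\big)\le C\tau^{a/4-1}|x_v-x_{\tilde v}|^{3/4}.$$

Take a Euclidean minimal spanning tree of the points $x_v(\tau)$. Removing a tree edge $v\tilde v$ leaves a component $\mathcal C\ni v$, and minimality gives $R_{\mathcal C}=|x_v-x_{\tilde v}|$. Use the first variation of length, the identity $\sum\Omega_v=0$, and summation by parts on the tree:
$$1=\Big|\frac{dL}{d\tau}\Big|=\Big|\sum_v\langle\Omega_v,\Xi_v\rangle\Big|\le\sum_{v\tilde v}\Big|\sum_{u\in\mathcal C}\Omega_u\Big|\,|\Xi_v-\Xi_{\tilde v}|\le C\big(\beta(\tau)+\tau\big)\tau^{a/4-1}.$$
Thus $\beta(\tau)\ge c\tau^{1-a/4}$ for small $\tau$. ∎

**Proof of Theorem C.** The nets of Lemma 8.1 have boundedly many edges, so their graph is constant along the ultrafilter. By Lemma 8.3, $L(P)\to E_*$. Lemmas 9.1 and 8.2, with $L_0=E_*$, give $|L(P)-E_*|\lesssim h^{1/(1-\gamma)}$; this is trivial if $P$ is empty. Hence
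$$|E-E_*|\lesssim h^{41/40}+h^{1/(1-\gamma)} .$$
Since $h=\sqrt\varepsilon\,|\log\varepsilon|$, we obtain $|E-E_*|\le\varepsilon^\theta$ for some $\theta>1/2$. This holds on a set of indices in the ultrafilter, and hence for infinitely many $k$. ∎
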